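# Hausdorff measures of inhomogeneous Diophantine approximation in arbitrary boxes

Claude

*Autonomous unpublished manuscript*

**Abstract –** Bugeaud and Laurent computed the exponents of approximation to a Lebesgue generic point by a given system of linear forms. We replace their asymptotic statement by an exact criterion, valid for every Hausdorff measure and for an arbitrary sequence of boxes. No nesting or regularity of the boxes is assumed, so that multiplicative approximation is included. The criterion is the convergence of a series built from the integer solutions of the transposed homogeneous inequalities.

## 1. Introduction and results.

Bugeaud and Laurent [3] showed that the small values of a system of linear forms govern the approximation of almost every point by the transposed system. Their theorem concerns exponents, Lebesgue measure and the supremum norm. Our purpose is to remove these three restrictions at the same time.

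We write $|\cdot|$ for the supremum norm, $\|\cdot\|$ for the distance to the integer points, and $\lambda$ for Lebesgue measure on $\mathbf T^n=\mathbf R^n/\mathbf Z^n$. Let $A$ be a real matrix with $n$ rows and $m$ columns. Its rows define linear forms $L_1,\dots,L_n$, and its columns define linear forms $M_1,\dots,M_m$.

Let $w(A,\theta)$, resp. $\hat w(A,\theta)$, be the supremum of the $w$ such that the system $\|Ax+\theta\|\le X^{-w}$, $|x|\le X$ has an integer solution for arbitrarily large $X$, resp. for all large $X$. The homogeneous exponents correspond to $\theta=0$ and $x\ne0$. The Theorem of [3] states that
$$w(A,\theta)\ge 1/\hat w({}^tA)\quad\text{and}\quad \hat w(A,\theta)\ge 1/w({}^tA),\tag{1}$$
with equality for almost all $\theta$.

For each $k\ge1$, take arbitrary real numbers $X_{k,1},\dots,X_{k,m}\ge3$ and $Y_{k,1},\dots,Y_{k,n}\ge1$. For $\eta>0$, let $E_k(\eta)$ be the set of $\theta\in\mathbf T^n$ for which
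$$|x_j|\le\eta X_{k,j}\quad(1\le j\le m),\qquad \|L_i(x)+\theta_i\|\le\eta/Y_{k,i}\quad(1\le i\le n)\tag{2}$$
has a solution $x\in\mathbf Z^m$. Let $W(\eta)$ be the set of $\theta$ for which (2) has solutions with $\min\{k,|x|\}$ arbitrarily large. On the homogeneous side, put
$$D_k=\{y\in\mathbf Z^n:\ |y_i|\le Y_{k,i}\text{ and }\|M_j(y)\|\le1/X_{k,j}\text{ for all }i,j\}.$$
We assume only that
$$\lim_{k\to\infty}\ \max_j X_{k,j}\|M_j(y)\|=\infty\quad\text{for every non-zero }y\in\mathbf Z^n.\tag{3}$$
This holds if $A\mathbf Z^m+\mathbf Z^n$ is dense, which is the standing assumption of [3], and $\min_jX_{k,j}\to\infty$. Without (3) there is no zero–one law, as one sees by taking $A=0$ and $Y_{k,i}$ constant.

A *dimension function* is a positive, continuous, non-decreasing function $f$ on $(0,1]$, tending to $0$ at $0$, such that $\rho^{-n}f(\rho)$ is non-increasing. We normalize it by $f(1)=1$, and write $\mathcal H^f$ and $\mathcal H^f_\infty$ for the Hausdorff measure and content. Define the *cost* of a non-empty finite set $F\subset\mathbf Z^n$ by
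$$h(F)=\frac{T^nf(1/T)}{\operatorname{Card}F},\qquad T=T(F)=\max\Big\{1,\max_{y\in F}|y|\Big\}.$$
Define successively
$$\nu_k=\min\Big\{1,\ \min_F\Big(h(F)-\sum_{j<k,\ D_j\supset F}\nu_j\Big)\Big\},\tag{4}$$
where $F$ runs over the subsets of $D_k$ containing a non-zero point. By induction, $\nu_k\ge0$. Here is our main result.

**Theorem.** *Assume (3), and let $f$ be any dimension function. For every $\eta>0$ and every non-empty open set $O\subset\mathbf T^n$,*
$$\mathcal H^f(W(\eta)\cap O)=\begin{cases}0&\text{if }\sum\nu_k<\infty,\\ \mathcal H^f(O)&\text{if }\sum\nu_k=\infty.\end{cases}$$
*The series converges if and only if the following condition holds.*

(C) *For all large $k$, one can choose $F_k\subset D_k$, containing a non-zero point, so that the sum of the costs of the distinct sets $F_k$ is finite.*

In the simplest case, $A=(\xi)$ is a badly approximable number and $Y_k\ge X_k$. Then $h(D_k)\asymp X_kf(1/Y_k)$, which is the usual term in a law of Jarník type. In general a part of $D_k$ may be cheaper than the whole, and many sets $D_k$ may share this part. Formula (4) accounts for both phenomena.

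Let $\psi$ be non-increasing, with values in $(0,1]$. Denote by $W_\psi$ and $W_\psi^\times$ the sets of $\theta$ for which, respectively,
$$\|Ax+\theta\|\le\psi(|x|)\qquad\text{and}\qquad\prod_{i=1}^n\|L_i(x)+\theta_i\|\le\psi(|x|)$$
have infinitely many solutions. For $l\ge2$, take all the $X_j$ equal to $2^l$. In the first case, take all the $Y_i$ equal to $1/\psi(2^l)$. In the second, take all $n$-tuples of powers of two whose product lies in $[1/\psi(2^l),2/\psi(2^l))$. The set under consideration then lies between $W(1)$ and $W(4)$. Thus the Theorem determines $\mathcal H^f(W_\psi)$ and $\mathcal H^f(W^\times_\psi)$ for all $f$ and $\psi$ whenever $A\mathbf Z^m+\mathbf Z^n$ is dense.

Let us compare this with earlier work. The Lebesgue measure of $W_\psi$ was found by Kurzweil [14] for badly approximable matrices, and by Fuchs and Kim [8] for $m=n=1$. In the latter case, its dimension was found by Kim, Rams and Wang [11]. A version of (1) with fixed weights is proved in [5].

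The closest result is due to Kim and Neckrasov [12]. They determine $\lambda(W_\psi)$ for every matrix, provided that $\psi(2^{l+1})\le\varrho\psi(2^l)$ for some $\varrho<1$ and all large $l$. For Hausdorff measures they obtain two sufficient conditions, which are not complementary. For $(m,n)=(1,2)$, Harrap [9] determined $\lambda(W_\psi^\times)$ for a fixed $\psi$ and almost all $A$.

The Theorem has a finite version, which is uniform in all the data and does not require (3).

**Proposition 1.** *For every matrix $A$, every dimension function $f$ and every finite set $I$ of indices,*
$$\mathcal H^f_\infty\Big(\bigcup_{k\in I}E_k(\eta)\Big)\asymp\min_{\mathcal F}\sum_{F\in\mathcal F}h(F).$$
*The minimum is over the families $\mathcal F$ of non-empty sets such that each $D_k$, $k\in I$, contains a member of $\mathcal F$. The implied constants depend only on $m$, $n$ and $\eta$.*

For the dimension we obtain a closed formula.

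**Corollary.** *Assume (3), and let $N_k(T)$ be the number of $y\in D_k$ with $|y|\le T$. Then*
$$\dim W(\eta)=n-\liminf_{k\to\infty}\ \max_{T\ge2}\frac{\log N_k(T)}{\log T}.$$

Taking $X_{k,j}=k$ and $Y_{k,i}=k^w$ for $k\ge3$ gives the dimension of the sets $\mathcal U_w(A)$, asked for in Section 6 of the arXiv version of [3]. The boxes described above give the dimension of their multiplicative analogues.

For uniform approximation we do not obtain an exact law; see [13] for dimension results in the supremum norm. However, a short argument extends both equalities in (1). Define $w^\times(A,\theta)$ and $\hat w^\times(A,\theta)$ by means of the system
$$\prod_{i=1}^n\|L_i(x)+\theta_i\|\le X^{-nw},\qquad |x|\le X.$$
Let $\Psi(X)$ be the supremum of $(Y_1\cdots Y_n)^{1/n}$ over the $Y_i\ge1$ such that the system $|y_i|<Y_i$, $\|{}^tAy\|<1/X$ has no non-zero integer solution.

**Proposition 2.** *Let $A$ be any matrix, and let $\mathcal M\subset\mathbf R^n$ be a connected analytic manifold of positive dimension. At almost every point of $\mathcal M$, each of $w$, $\hat w$, $w^\times$, $\hat w^\times$ attains its minimum over the affine hull of $\mathcal M$. If this hull is $\mathbf R^n$, the four minima are*
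$$\frac1{\hat w({}^tA)},\qquad\frac1{w({}^tA)},\qquad\limsup_{X\to\infty}\frac{\log\Psi(X)}{\log X},\qquad\liminf_{X\to\infty}\frac{\log\Psi(X)}{\log X}.$$

Targets on certain affine subspaces are studied in [15]. Targets on non-degenerate manifolds are studied in [2], under Diophantine conditions on $A$.

The paper is arranged as follows. Section 2 collects facts on lattice points in boxes. Section 3 contains the main combinatorial estimate, which Section 4 converts into a bound for Hausdorff content. The Theorem and Proposition 1 are proved in Section 5, the Corollary in Section 6, and Proposition 2 in Section 7.

## 2. Lattice points in boxes.

Put $d=m+n$ and
$$\Lambda=\{z=(y,\xi):\ y\in\mathbf Z^n,\ \xi\in{}^tAy+\mathbf Z^m\}\subset\mathbf R^d.$$
We call the elements of $\mathcal T=(\mathbf Z\cup\{-\infty\})^d$ *boxes*. They are ordered coordinatewise, with minimum $\wedge$ and maximum $\vee$. An integer $r$ also stands for $(r,\dots,r)$. For $t\in\mathcal T$, set
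$$B(t)=\prod_j[-2^{t_j},2^{t_j}],\qquad D(t)=\Lambda\cap B(t),\qquad N(t)=\operatorname{Card}D(t).$$
Let $|\cdot|_t$ be the gauge of $B(t)$, and let $V(t)$ be the real vector space generated by $D(t)$, which we call the *span* of $t$. Put also
$$\Delta(s,t)=\frac{N(s\vee t)\,N(s\wedge t)}{N(s)\,N(t)}.$$
In Sections 2 and 3, implied constants depend only on $d$.

**Lemma 1.** (a) *For $j\ge0$, we have $N(t+j)\le2^{d(j+1)}N(t)$.*

(b) *We have $\operatorname{Card}(D(s)+D(t))\gg N(s)N(t)/N(s\wedge t)$, and $\Delta(s,t)\gg1$.*

(c) *If $u\le v$, and some $z\in V(u)\cap B(v)$ satisfies $|z|_u\ge2^\ell$, then $N(v)\gg2^\ell N(u)$.*

*Proof.* For (a), cover $B(t+j)$ by $2^{d(j+1)}$ translates of $B(t-1)$. Each contains at most $N(t)$ lattice points.

A point has at most $N((s\wedge t)+1)$ representations in $D(s)+D(t)$, and this sumset lies in $D((s\vee t)+1)$. So (b) follows from (a).

For (c), choose $\gg2^\ell$ points of the segment $[0,z]$ at mutual distance at least $d+3$ for $|\cdot|_u$. Rounding coordinates in a basis of $V(u)$ taken from $D(u)$ moves each of them by at most $d/2$ to a lattice point. The translates of $D(u)$ by these lattice points are disjoint and lie in $(d+2)B(v)$. We conclude by (a). ∎

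Let $R$ be a large integer depending only on $d$, to be fixed in Lemma 3. We say that $u$ is *reduced* if it is the smallest box containing $D(u)$ and if $V(u-R)=V(u+2)$.

**Lemma 2.** *Below every box $t$ there is a reduced box $u$ with $N(u)\gg N(t)$.*

*Proof.* Two consecutive spaces among the $V(t-j(R+2))$, $0\le j\le d+1$, coincide. Hence some $t'=t-O(1)\le t$ satisfies $V(t'-R)=V(t'+2)$. Let $u$ be the smallest box containing $D(t')$. If $z\in D(t'-R)$, then $2^Rz\in D(u)$, so $z\in D(u-R)$. Thus
$$V(t'-R)\subset V(u-R)\subset V(u+2)\subset V(t'+2),$$
and $u$ is reduced. Lemma 1(a) gives $N(u)=N(t')\gg N(t)$. ∎

The next lemma obtains an exponential gain from polynomially many distinct spans.

**Lemma 3.** *Put $b_0=(2d+2)2^d$, and let $q\ge2$ be an integer. Among more than $q^{b_0}$ reduced boxes with distinct spans, there are two, $u$ and $u'$, such that $\Delta(u,u')\ge2^q$.*

*Proof.* Call a sequence of boxes *monotone* if each coordinate is weakly monotone along it. Consider first a monotone sequence $s=u_0,u_1,\dots,u_{2d+1}=t$ of reduced boxes with distinct spans. As $l$ grows, $s\wedge u_l$ decreases and $t\wedge u_l$ increases. Therefore
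$$V_l=V((s\wedge u_l)+2)+V((t\wedge u_l)+2)$$
takes at most $2d+1$ values. Since $V_l\subset V(u_l+2)=V(u_l-R)$, there exist $l$ and $z\in D(u_l-R)$ with $z\notin V_l$.

The sets $D(s)+D(t)+jz$, for $0\le j<2^R$, are disjoint. Otherwise $jz=z'+z''$, with $0<j<2^R$, $z'\in\Lambda\cap2B(s)$ and $z''\in\Lambda\cap2B(t)$. Now $jz\in B(u_l)$, and in each coordinate one of $s,t$ is at most $u_l$. Hence $z'$ and $z''$ lie in $3B(u_l)$, which gives $z\in V_l$, a contradiction.

These sets lie in $3B(s\vee t)$. Lemma 1 therefore yields $\Delta(s,t)\gg2^R$, with a constant independent of $R$.

For any monotone triple $s,v,t$, cancellation gives
$$\Delta(s,t)=\Delta(s,v)\,\Delta(v,t)\,\Delta(s\vee v,v\vee t)\,\Delta(s\wedge v,v\wedge t)\gg\Delta(s,v)\,\Delta(v,t).$$
Fix $R$ large enough to absorb both implied constants. Then the ends of a monotone sequence of $q(2d+1)+1$ reduced boxes with distinct spans satisfy $\Delta\ge2^q$.

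By the Erdős–Szekeres theorem [6], a sequence of $l$ numbers has a weakly monotone subsequence of length at least $\sqrt l$. Applying it to each coordinate in turn gives a monotone sequence of at least $q^{2d+2}\ge q(2d+1)+1$ of our boxes. ∎

## 3. A packing lemma.

For integers $r\ge0$, put $g(r)=2^{nr}f(2^{-r})$. This function is non-decreasing and $g(0)=1$. A *node* of scale $r\ge0$ is a pair $(u,r)$, where $u$ is a box with $u\le r$.

Let $\nu$ be a non-zero, finitely supported positive measure on $\mathcal T$, of total mass $|\nu|$. Put
$$c(u)=\nu\{t:t\ge u\},\qquad\Phi(t,r)=\frac1{g(r)}\sum_s\nu(s)N(s\wedge t\wedge r).$$
We call $\nu$ *admissible* if $c(u)N(u)\le g(r)$ for every node. In particular, $|\nu|\le1$.

Admissibility is a one-box condition in the sense of multi-parameter Carleson embeddings. Such conditions are known to suffice for product weights, but not for general ones; see [1, 16]. Here Lemma 3 takes the place of the product structure. Sorting interactions by the span of lattice points is also used in [12].

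Let $\nu$ be admissible. For $i\ge1$, let $\mathcal N_i$ be the set of nodes $(u,r)$ such that $u$ is reduced and
$$2^{-i}<c(u)N(u)/g(r)\le2^{1-i}.$$
A *line* is a set $\{(a+re,r):r\ge0\}$, with $a\in\mathcal T$ and $e\in\{0,1\}^d$. A *segment* is a non-empty subset of some $\mathcal N_i$ which lies on a line, and on which $V(u)$ and $\lfloor\log_2c(u)\rfloor$ are constant. The boxes of a segment are finite in number and totally ordered. We call the smallest its *foot* and the largest its *top*.

**Lemma 4.** *There is a constant $b=b(d)$ such that each $\mathcal N_i$ can be partitioned into finitely many segments, whose tops $v$, counted with multiplicity, satisfy*
$$\sum_vc(v)\varphi(v)\ll i^b\sum_t\nu(t)\varphi(t)\tag{5}$$
*for every non-decreasing function $\varphi\ge0$ on $\mathcal T$.*

*Proof.* **Construction of the segments.** Put $\ell=C_1i$, where $C_1=C_1(d)$ is a large integer. For a box $t$, a subspace $V$ and a coordinate $j$ not vanishing on $V$, consider
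$$\xi_j(T)=\max\{z_j:\ z\in V\cap B(t),\ |z|\le T\}.$$
This function is concave and non-decreasing, and $\xi_j(0)=0$. It is piecewise affine with $O(1)$ pieces, since the pairs $(z,T)$ are subject to $O(1)$ linear inequalities. Each piece has the form $\alpha+\beta T$ with $\alpha,\beta\ge0$. On such a piece, $\log_2\xi_j(2^r)$ is within $1$ of $\log_2\alpha$ or of $r+\log_2\beta$.

Let $(u,r)\in\mathcal N_i$ have span $V$, and let $t\ge u$. Then $\xi_j(2^r)>2^{u_j-1}$. We say that $t$ *follows* the node if also $\xi_j(2^r)<2^{u_j+\ell}$ for all these $j$. The nodes of span $V$ followed by $t$ therefore lie on a set $\mathcal L(t,V)$ of $O(\ell^d)$ lines.

If $t\ge u$ does not follow the node, some $z\in V\cap B(t\wedge r)$ has $|z|_u=2^\ell$. Let $u'$ be the smallest box containing $B(u)$ and $z$. Then $u\le u'\le u+\ell$ and $u'\le t\wedge r$. By Lemma 1(c),
$$c(u')\le g(r)/N(u')\ll2^{i-\ell}c(u).$$
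There are at most $(\ell+1)^d$ possibilities for $u'$. Hence, for $C_1$ large, the boxes following the node have mass at least $c(u)/2$.

At most $2^d$ lines pass through a node. We can thus assign to $(u,r)$ a line through it which belongs to $\mathcal L(t,V)$ for a set of $t\ge u$ of mass at least $2^{-d-1}c(u)$. We partition $\mathcal N_i$ according to this line, the span and $\lfloor\log_2c(u)\rfloor$.

For a family $\mathcal V$ of these segments, let $\Sigma(\mathcal V)$ be the sum of $c(v)$ over their tops. Let $\mathcal V^+$ be the set of boxes lying above one of these tops.

Suppose that all members of $\mathcal V$ have span $V$. On a given line, the values $c(v)$ lie in distinct dyadic intervals, so their sum is at most four times the largest. It is therefore $\ll$ the mass of the $t\in\mathcal V^+$ for which this line is in $\mathcal L(t,V)$. Summing over the lines, we obtain, for a single span,
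$$\Sigma(\mathcal V)\le P_0\,\nu(\mathcal V^+),\qquad 1\le P_0\ll i^d.\tag{6}$$

**Summation over the spans.** Fix $T_0$ such that $N\le T_0$ on the support of $\nu$. Let $K\ge1$ be the least constant such that
$$\sum_t\nu(t)\sup_r\Phi(t,r)\le K|\nu|\tag{7}$$
holds for *all* admissible measures carried by $\{N\le T_0\}$. Clearly $K\le T_0$. Put
$$q=\lceil C_2(i+\log_2K)\rceil,\qquad P=2q^{b_0}P_0,$$
with $C_2=C_2(d)$ large. We claim that every family $\mathcal V$ satisfies
$$\Sigma(\mathcal V)\le P\,\nu(\mathcal V^+).\tag{8}$$

Suppose that $\mathcal V$ is a minimal counterexample, and write $\Sigma=\Sigma(\mathcal V)$. By removing one segment, we see that all its subfamilies, including itself, satisfy (8) with $P+1$ in place of $P$. Apply this to the segments whose top lies above a given box. It shows that
$$\nu'=(P+1)^{-1}\sum_{\mathcal V}c(v)\delta_v$$
is admissible. Moreover, $\nu'$ is carried by $\{N\le T_0\}$.

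Call a pair of segments of $\mathcal V$ *good* if their tops satisfy $\Delta(v,v')\ge2^q$. Let $k(t)$ be the number of distinct spans of the tops below $t$. Applying Lemma 3 repeatedly, and deleting one member of the pair found each time, we get at least $k(t)-q^{b_0}$ good pairs below $t$. By (6),
$$\sum_{\rm good}c(v\vee v')\ge\sum_{t\in\mathcal V^+}\nu(t)\big(k(t)-q^{b_0}\big)\ge\frac\Sigma{P_0}-\frac{q^{b_0}\Sigma}{P}=\frac\Sigma{2P_0}.$$

In each segment, choose a node $(v,r)$ whose box is the top. For a good pair with $r\le r'$,
$$c(v\vee v')\le\frac{g(r')}{N(v\vee v')}\le2^{-q}\,\frac{g(r')N(v\wedge v')}{N(v)N(v')}\le2^{2i-q}c(v)c(v')\frac{N(v\wedge v'\wedge r)}{g(r)}.$$
By (7) for $\nu'$, the sum of the right-hand sides is at most $2^{2i-q}(P+1)K\Sigma$. This is less than $\Sigma/(2P_0)$ when $C_2$ is large. The claim follows.

**The constant $K$ is bounded.** Let $m_i(t)$ be the number of segments of $\mathcal N_i$ whose foot is below $t$. Since $c$ varies by less than a factor $2$ on a segment, (8) gives
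$$\sum_t\nu(t)m_i(t)\ll(i+\log_2K)^b|\nu|,\qquad b=b_0+d.\tag{9}$$

Let $i(t,r)$ be the least $i$ for which $\mathcal N_i$ contains a node $(u,r)$ with $u\le t$. Apply Lemma 2 to each $s\wedge t\wedge r$, and note that a segment has at most one node of each scale. We get
$$\Phi(t,r)\ll\sum_{u\le t\wedge r,\ u\text{ reduced}}\frac{c(u)N(u)}{g(r)}\ll\sum_{i\ge i(t,r)}2^{-i}m_i(t).\tag{10}$$

Estimates (9) and (10) hold for every measure occurring in the definition of $K$. Hence $K\ll(1+\log K)^b$, so that $K\ll1$. Finally, (5) follows by applying (8) to the segments with $\varphi(v)>x$ and integrating over $x>0$. ∎

From now on, we use (9) with $K\ll1$.

## 4. Transference lemmas.

Call a box *proper* if its coordinates are finite and the last $m$ of them are $\le0$. For a proper box $t$, let $S_\eta(t)\subset\mathbf T^n$ be the set of points $\epsilon-Ax$, where $\epsilon\in\mathbf R^n$ and $x\in\mathbf Z^m$ satisfy
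$$|\epsilon_i|\le\eta2^{-t_i},\qquad|x_j|\le\eta2^{-t_{n+j}}.$$
Let $\mu_{t,\eta}$ be the law of $\epsilon-Ax$ when $(\epsilon,x)$ is uniformly distributed in this range. Let $\lambda_{t,\eta}$ be the restriction of $N(t)\lambda$ to $S_\eta(t)$.

Write $\eta U_r$ for the closed ball of centre $0$ and radius $\eta2^{-r}$ in $\mathbf T^n$. For $r\ge0$, we have
$$S_\eta(t\wedge r)\subset S_\eta(t)+\eta U_r,\qquad S_\eta(t)+\eta'U_r\subset S_{\eta+\eta'}(t\wedge r).\tag{11}$$
Implied constants may now depend also on $\eta$ and $\eta'$.

**Lemma 5.** *There is $\kappa=\kappa(d)\ge1$ such that the following hold for all proper boxes.*

(a) *If $\theta\in S_\eta(t)$, then $\|y\cdot\theta\|\le d\eta|z|_t$ for all $z=(y,\xi)\in\Lambda$. Conversely, if $\|y\cdot\theta\|\le\eta|z|_t$ for all $z\in\Lambda$, then $\theta\in S_{\kappa\eta}(t)$. If $D(u)\subset D(t)$, then $S_1(t)\subset S_{2d\kappa}(u)$.*

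(b) *The density of $\mu_{t,\eta}$ is $\ll N(t)$, and $\lambda(S_\eta(t))\asymp1/N(t)$.*

(c) *We have $\lambda(S_\eta(s)\cap S_\eta(t))\ll N(s\wedge t)/(N(s)N(t))$.*

(d) *A ball $Q$ of radius $\eta'2^{-r}$ satisfies $\lambda_{t,\eta}(Q)\ll2^{-nr}N(t\wedge r)$. If its centre lies in $S_\eta(t)$, then $\lambda_{t,\eta+1}(Q)\gg2^{-nr}N(t\wedge r)$.*

*Proof.* (a) The first assertion follows from $y\cdot(\epsilon-Ax)\equiv y\cdot\epsilon-x\cdot\xi\pmod1$.

The converse is classical transference [4, Chapter XI], and we recall the argument. Rescale so that $B(t)$ is the unit cube. Take a basis $z_1,\dots,z_d$ of the lattice whose product of norms is $\ll$ the determinant. The dual basis satisfies $|z_j^*|\ll1/|z_j|$. Rounding the coordinates of the dually rescaled point $(\theta,0)$ in this basis gives a dual lattice point at distance $\ll\eta$. This suffices, since the dual of $\Lambda$ is $\{(Ax+p,-x):x\in\mathbf Z^m,\ p\in\mathbf Z^n\}$.

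Suppose that $D(u)\subset D(t)$ and $\theta\in S_1(t)$. For a non-zero $z\in D(u)$, its largest multiple in $D(u)$ shows that $|z|_t\le2|z|_u$. Thus $\|y\cdot\theta\|\le2d|z|_u$. This inequality is trivial for $z\notin D(u)$, and the last assertion follows.

(b) Take a non-negative Schwartz function which is at least $1$ on $[-\eta,\eta]^d$ and whose Fourier transform is supported in $[-1,1]^d$. After rescaling, Poisson summation shows that each $\theta$ has $\ll2^{-\sum t_j}N(t)$ representations $\epsilon-Ax$. The range of $(\epsilon,x)$ has measure $\gg2^{-\sum t_j}$. This proves the density bound, and hence $\lambda(S_\eta(t))\gg1/N(t)$.

Choose $j\ge2$ with $d\eta2^{-j}\le1/6$. The points of $D(t-j)$ have distinct components $y$. By (a), the sum of $e^{2\pi iy\cdot\theta}$ over these points has modulus at least $N(t-j)/2$ on $S_\eta(t)$. Parseval's identity gives $\lambda(S_\eta(t))\le4/N(t-j)\ll1/N(t)$.

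(c), (d) For symmetric compact sets $G,G'\subset\mathbf T^n$, we have
$$\lambda(G\cap G')\,\lambda(G+G')\le\lambda(G+G)\,\lambda(G'+G'),$$
$$\lambda(G)\,\lambda(G')\le\lambda(G+G')\,\lambda\big((G+G)\cap(G'+G')\big).$$
These follow by integrating $1_{G+G}*1_{G'+G'}$ and $1_G*1_{G'}$ over $G+G'$.

Since $S_\eta(s)+S_\eta(t)\supset S_\eta(s\wedge t)$, the first inequality and (b) give (c). The two inequalities, together with (11), give
$$\lambda(S_\eta(t)\cap\eta U_r)\asymp2^{-nr}N(t\wedge r)/N(t)$$
for every $\eta>0$. Assertion (d) follows by translation by a point of $S_\eta(t)\cap Q$. ∎

Fix now a finite family of balls in $\mathbf T^n$, of radii $2^{-r}$ with integer *scales* $r\ge0$. Let $\Omega$ be their union, and let $\varepsilon$ be the sum of $f(2^{-r})$ over the family. For a set $J$ of scales, let $\Omega_\eta(J)$ be the union of the balls with scale in $J$, each dilated by $\eta$ about its centre.

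The difficulty is to treat all scales at once, without losing a factor depending on their number. We begin with boxes whose cost is essentially constant over the scales involved.

**Lemma 6.** *Consider finitely many proper boxes $v_l$, weights $a_l>0$ and non-empty sets of scales $J_l$. Suppose that, for every $l$ and all $r,r'\in J_l$,*
$$\frac{N(v_l\wedge r)}{g(r)}\le\Theta\,\frac{N(v_l\wedge r')}{g(r')}\qquad\text{and}\qquad\sum_{l'}a_{l'}\frac{N(v_l\wedge v_{l'}\wedge r)}{g(r)}\le\Gamma.$$
*Then, for $\eta\ge1$,*
$$\sum_la_l\,\lambda_{v_l,\eta}(\Omega_\eta(J_l))\ll\Big(\Theta\,\Gamma\,\varepsilon\sum_la_l\Big)^{1/2}.$$

*Proof.* Consider the dilated balls $Q$ which have scale $r_Q\in J_l$ and meet $S_\eta(v_l)$. By Vitali's lemma, there is a subfamily $\mathcal Q_l$ such that the balls $2Q$ are disjoint and the balls $10Q$ cover the whole family. By Lemma 5(d), the sum to be estimated is
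$$\ll\sum_Qf(2^{-r_Q})\sum_{l:\,Q\in\mathcal Q_l}a_l\frac{N(v_l\wedge r_Q)}{g(r_Q)}.$$
Put $r_l=\min J_l$. By the Cauchy–Schwarz inequality, the square of this expression is at most
$$\varepsilon\Theta\sum_{l,l'}a_la_{l'}\frac{N(v_l\wedge r_l)}{g(r_l)}\sum_{Q\in\mathcal Q_l\cap\mathcal Q_{l'}}2^{-nr_Q}N(v_{l'}\wedge r_Q).$$
Each term of the inner sum is $\ll\lambda_{v_{l'},\eta+1}(2Q)$, by Lemma 5(d). The balls $2Q$ are disjoint and lie in $S_{4\eta}(v_l\wedge r_l)$. By Lemma 5(c), the inner sum is therefore
$$\ll N(v_l\wedge v_{l'}\wedge r_l)/N(v_l\wedge r_l).$$
The second hypothesis concludes the proof. ∎

**Lemma 7.** *For every $\delta>0$ there is a constant $C$, depending only on $\delta$ and $d$, such that every admissible measure $\nu$ carried by proper boxes satisfies*
$$\sum_t\nu(t)\lambda_{t,1}(\Omega)\le\delta|\nu|+C\varepsilon.$$
*The same holds for countable families of balls.*

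*Proof.* The countable case follows from the finite one by monotone convergence. Only the finitely many scales of our balls are considered below.

Call $t$ in the support of $\nu$ *regular* if $m_i(t)\le C_3i^{b+2}$ for all $i$. By (9) and Lemma 5(b), the other boxes contribute at most $\delta|\nu|/2$ when $C_3=C_3(\delta,d)$ is large. We write $\lesssim$ for an inequality up to a factor $C(\delta,d)\,i^{O(1)}$.

Fix $i$, and consider the pairs $(t,r)$ with $t$ regular and $i(t,r)=i$. By (10), they satisfy
$$\Phi(t,r)\lesssim2^{-i}.\tag{12}$$
Attach to each such pair a segment of $\mathcal N_i$ containing a node $(u,r)$ with $u\le t$. Let $v$ be its top. Call the pair *inner* if $D(v\wedge r)\subset D(t)$, and *outer* otherwise.

**Outer pairs.** Suppose that $(t,r)$ and $(t,r')$ are attached to the same segment, through nodes $(u,r)$ and $(u',r')$. Admissibility gives
$$N(v\wedge r)\le g(r)/c(v)\le2^{i+1}N(u).$$
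Since $V(v)=V(u)$, Lemma 1(c) shows that every $z\in D(v\wedge r)$ has $|z|_u\le2^\ell$, where $\ell=O(i)$.

Assume that $r'\ge r+\ell$. In each coordinate, either $u'_j\ge u_j+\ell$ or $u'_j=v_j$. Hence $D(v\wedge r)\subset D(u')\subset D(t)$, and $(t,r)$ is inner.

Each regular $t$ therefore occurs in at most $\ell\,m_i(t)\lesssim1$ outer pairs. Apply Lemma 6 to these pairs, with box $t$, weight $\nu(t)$ and set of scales $\{r\}$. We have $\Theta=1$, and $\Gamma\lesssim2^{-i}$ by (12). Thus
$$\sum_{\rm outer}\nu(t)\lambda_{t,1}(\Omega_1(\{r\}))\lesssim(2^{-i}\varepsilon|\nu|)^{1/2}.\tag{13}$$

**Inner pairs attached to one segment.** Fix a segment with top $v$, and put $a_v=c(v)$. Replacing the coordinates $-\infty$ of $v$ by very negative integers makes $v$ proper without changing $D(v)$. We do so, keeping the value $a_v$.

Let $J(t)$ be the set of $r$ such that $(t,r)$ is inner and attached to this segment, and put $J_v=\bigcup_tJ(t)$. We consider only the $t$ with $J(t)\ne\emptyset$. They lie above the foot, so their mass is at most $2a_v$. For $r\in J(t)$,
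$$2^{-i-1}\le a_vN(v\wedge r)/g(r)\le\Phi(t,r)\lesssim2^{-i}.\tag{14}$$

Put $\eta=2d\kappa+2$, $r_t=\max J(t)$ and
$$\phi_t=\frac{N(t\wedge r_t)}{N(v\wedge r_t)}\,1_{S_\eta(t\wedge r_t)}.$$
We claim that
$$\lambda_{t,1}(\Omega_1(J(t)))\ll\int_{\Omega_\eta(J_v)}\phi_t\,d\lambda_{v,\eta}.\tag{15}$$

Take a maximal $2\eta2^{-r_t}$-separated subset of $\Omega_1(J(t))\cap S_1(t)$, with $p$ points. By Lemma 5(d), the left side of (15) is $\ll p\,2^{-nr_t}N(t\wedge r_t)$.

By Lemma 5(a) and (11), each of these points is within $2d\kappa\,2^{-r_t}$ of $S_{2d\kappa}(v)$. The ball of radius $(\eta-1)2^{-r_t}$ around it therefore has $\lambda_{v,\eta}$-measure $\gg2^{-nr_t}N(v\wedge r_t)$. These balls are disjoint and lie in $\Omega_\eta(J_v)\cap S_\eta(t\wedge r_t)$. This proves (15).

Next, Lemma 5(d) gives $\lambda_{v,\eta}(Z)\ll N(v\wedge r)\lambda(Z+U_r)$ for every compact set $Z$. Suppose that $r_s\le r_t$, and apply this with $r=r_t$ to the support of $\phi_s\phi_t$. By Lemma 5(c) and (14),
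$$\int\phi_s\phi_t\,d\lambda_{v,\eta}\ll\frac{N(s\wedge t\wedge r_s)}{N(v\wedge r_s)}\ll2^ia_v\frac{N(s\wedge t\wedge r_s)}{g(r_s)}.$$
Together with (12), this yields
$$\int\Big(\sum_t\nu(t)\phi_t\Big)^2d\lambda_{v,\eta}\ll2^ia_v\sum_s\nu(s)\Phi(s,r_s)\lesssim a_v^2.$$
By (15) and the Cauchy–Schwarz inequality,
$$\sum_t\nu(t)\lambda_{t,1}(\Omega_1(J(t)))\lesssim a_v\,\lambda_{v,\eta}(\Omega_\eta(J_v))^{1/2}.\tag{16}$$

**Summation over the segments.** Apply Lemma 6 to the triples $(v,a_v,J_v)$ with $J_v\neq\emptyset$. We have $\Theta\lesssim1$ by (14), and $\sum a_v\lesssim|\nu|$ by (5). For $r\in J(t)$, estimates (5) and (12) give
$$\sum_{v'}a_{v'}\frac{N(v\wedge v'\wedge r)}{g(r)}\le\sum_{v'}a_{v'}\frac{N(t\wedge v'\wedge r)}{g(r)}\lesssim\Phi(t,r)\lesssim2^{-i}.$$
So $\Gamma\lesssim2^{-i}$. By the Cauchy–Schwarz inequality and Lemma 6, the sum of (16) over all segments is
$$\lesssim|\nu|^{1/2}(2^{-i}\varepsilon|\nu|)^{1/4}.$$

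Add (13) and sum over $i$. The regular boxes contribute at most
$$C(\delta,d)\big(\varepsilon^{1/2}|\nu|^{1/2}+\varepsilon^{1/4}|\nu|^{3/4}\big).$$
Young's inequality completes the proof. ∎

## 5. Proof of the Theorem and of Proposition 1.

Let $t_k$ be the largest box whose half-sides are at most
$$Y_{k,1},\dots,Y_{k,n},\ 1/X_{k,1},\dots,1/X_{k,m}.$$
It is proper, and
$$S_{\eta/2}(t_k)\subset E_k(\eta)\subset S_\eta(t_k).$$
The map $(y,\xi)\mapsto y$ embeds $D(t_k)$ in $D_k$.

Consider a non-empty set $F$ and a finite non-empty set of indices $k$ with $F\subset D_k$. Put $r=\lceil\log_2T(F)\rceil$, and let $u_F$ be the minimum of $r$ and of these $t_k$. Every point of $F$ lifts to $D(u_F+1)$, so
$$N(u_F)\gg\operatorname{Card}F.\tag{17}$$
The corresponding sets $E_k(\eta)$ lie in $S_\eta(u_F)$. By (11) and Lemma 5(b), the latter set meets $\ll2^{nr}/N(u_F)$ dyadic cubes of side $2^{-r}$. The union over these indices therefore satisfies
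$$\mathcal H^f_\infty\Big(\bigcup_kE_k(\eta)\Big)\ll h(F).\tag{18}$$

**Lemma 8.** *Let $I$ be finite. Let $a_k\ge0$, $k\in I$, be not all zero and satisfy*
$$\sum_{k\in I,\ D_k\supset F}a_k\le h(F)\quad\text{for every non-empty finite }F.\tag{19}$$
*Then $\nu=\sum a_k\delta_{t_k}$ is admissible.*

*Let $C\ge1$. To each $F$ for which the left side of (19) is at least $h(F)/C$, one can attach a non-empty set $F'$, contained in every $D_k\supset F$ with $k\in I$. This can be done so that $h(F')\ll_Ch(F)$ and the distinct sets $F'$ have total cost $\ll_C|\nu|$.*

*Proof.* For admissibility, apply (19) to the projection of $D(u)$.

Given $F$, form $u_F$ and $r$ using all $k\in I$ with $D_k\supset F$. By Lemma 2 and (17), there is a reduced $u\le u_F$ with $N(u)\gg\operatorname{Card}F$. Since $c(u)\ge h(F)/C$, the node $(u,r)$ lies in some $\mathcal N_i$ with $i\ll_C1$.

Let $u_0$ be the foot of its segment, and let $F'$ be the projection of $D(u_0)$. Then
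$$h(F')\le2^ic(u_0)\le2^{i+1}c(u)\le2^{i+1}g(r)/N(u)\ll_Ch(F).$$
The bound on the total cost follows from the first of these inequalities and (5). ∎

*Proof of Proposition 1.* The upper bound follows from (18).

Choose the $a_k$ successively, each as large as (19) permits. Each $D_k$ then contains a set $F$ for which (19) is an equality. By Lemma 8, the minimum in the statement is $\ll|\nu|$.

We may assume that $\eta\le1$. The measure $\sum a_k\mu_{t_k,\eta/2}$ has mass $|\nu|$ and is carried by $\bigcup E_k(\eta)$. By Lemma 5(b) and Lemma 7 with a small $\delta$, every cover of this union by balls of dyadic radii satisfies $\varepsilon\gg|\nu|$. Since $f(2\rho)\le2^nf(\rho)$, the lower bound follows. ∎

*Proof of the Theorem.* By (3), a non-zero point belongs to only finitely many $D_k$. By (4), we have
$$\sum_{D_k\supset F}\nu_k\le h(F)$$
whenever $F$ contains a non-zero point. Hence (C) implies that the series converges. By (18), it also implies that the content of $\bigcup_{k\ge k_0}E_k(\eta)$ tends to $0$ as $k_0\to\infty$, so that $\mathcal H^f(W(\eta))=0$.

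Suppose that $\sum\nu_k$ converges. For large $k$ we have $\nu_k<1$. Then some $F_k\subset D_k$, containing a non-zero point, satisfies
$$h(F_k)=\sum_{j\le k,\ D_j\supset F_k}\nu_j.$$
The least index in this sum tends to infinity with $k$, so $h(F_k)\to0$.

Apply Lemma 8 with $I=\{1,\dots,k_1\}$, $C=\max\{1,\sum\nu_k\}$ and $a_k=\nu_k/C$. Each $D_k$ has finitely many subsets, so we can let $k_1\to\infty$ by a diagonal argument. We obtain sets $F_k'\subset D_k$ whose distinct members have finite total cost, and such that $h(F'_k)\to0$. In particular $F'_k\neq\{0\}$ for large $k$. This is (C).

Suppose now that $\sum\nu_k$ diverges. We may assume that $\eta\le1$. Let $G_q$ be the open set of $\theta$ for which (2) has a solution with $k\ge q$, $|x|\ge q$ and strict error inequalities. Then $\bigcap_qG_q\subset W(\eta)$.

Put $\mu_k=\mu_{t_k,\eta/2}$. Summing a geometric progression gives
$$|\hat\mu_k(y)|\ll1/\max_jX_{k,j}\|M_j(y)\|\qquad(y\ne0).$$
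By (3), $\mu_k$ tends weakly to $\lambda$. Also $\max_jX_{k,j}\to\infty$, so $\mu_k(G_q)\to1$ for every $q$.

Split the indices into consecutive blocks on which $1\le\sum\nu_k\le2$. On each block, normalize the $\nu_k$ to weights $a_k$ of sum $1$. They satisfy (19). Let $\pi_l=\sum a_k\mu_k$ be the probability measure associated with the $l$-th block. Then $\pi_l\to\lambda$ weakly and $\pi_l(G_q)\to1$.

For a half-open dyadic cube $Q$, write $f(Q)$ for the value of $f$ at its side. Suppose that dyadic cubes $Q_j\subset Q$ cover $G_q\cap Q$, with $\sum f(Q_j)<\infty$. Apply Lemmas 5(b) and 7 to balls containing the cubes with $j>j_0$. For any $\delta>0$, we get
$$\lambda(Q)=\lim_l\pi_l(G_q\cap Q)\le\sum_{j\le j_0}\lambda(Q_j)+\delta+C(\delta,d,\eta)\sum_{j>j_0}f(Q_j).$$
Letting $j_0\to\infty$ and then $\delta\to0$ gives $\lambda(Q)\le\sum\lambda(Q_j)$. Since $g$ is non-decreasing, every such cover satisfies
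$$\sum_jf(Q_j)\ge f(Q).\tag{20}$$

It remains to pass to the intersection of the $G_q$. This is a large intersection argument in the manner of Falconer [7]; see also [10].

Fix a dyadic cube $Q_0$. Suppose that $W(\eta)\cap\overline{Q_0}$ has content less than a small constant times $f(Q_0)$. Cover this set by open balls, and cover each ball by $O(1)$ dyadic cubes of comparable size. We can arrange that the resulting family $\mathcal Q$ of cubes has total $f$-sum less than $f(Q_0)$.

Call a dyadic cube $Q$ *light* if it lies in no member of $\mathcal Q$, and the members of $\mathcal Q$ inside it have $f$-sum less than $f(Q)$. The cube $Q_0$ is light.

Every light cube $Q$ contains a light cube of side at most $2^{-q}$ whose closure lies in $G_q$. Indeed, $G_q\cap Q$ is the disjoint union of the maximal dyadic cubes $Q'\subset Q$ with these two properties. Suppose that none of them is light. Cover $G_q\cap Q$ by the members of $\mathcal Q$ which contain some $Q'$, together with the remaining cubes $Q'$. The $f$-sum of this cover is at most that of the members of $\mathcal Q$ inside $Q$. This contradicts (20).

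We thus obtain nested light cubes which shrink to a point of $W(\eta)\cap\overline{Q_0}$. This point lies in one of the open balls. A small enough cube of the sequence is then contained in a member of $\mathcal Q$, a contradiction. Therefore
$$\mathcal H^f(W(\eta)\cap\overline{Q_0})\gg f(Q_0)$$
for every dyadic cube $Q_0$.

If $g$ is unbounded, summing over small cubes in $O$ gives $\mathcal H^f(W(\eta)\cap O)=\infty$. If $g$ is bounded, $\mathcal H^f$ is a multiple of $\lambda$, and the Lebesgue density theorem shows that $W(\eta)$ has full measure. ∎

## 6. The Corollary.

Let $\tau$ be the lower limit in the statement. By (3), for fixed $T$ we have $N_k(T)=1$ when $k$ is large. Hence $0\le\tau\le n$. We apply the Theorem with $f(\rho)=\rho^\alpha$.

If $0<\alpha<n-\tau$, there are infinitely many $k$ such that $N_k(T)\le T^{n-\alpha}$ for all $T\ge1$. Every non-empty subset of such a $D_k$ has cost at least $1$. Thus (C) fails, and $\dim W(\eta)\ge\alpha$.

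For the upper bound, we first show that there are only $O(r^d)$ distinct sets $D(t\wedge r)$ for each $r\ge1$. It is enough to prove that, for each $j$, the quantity $\lceil\log_2|z_j|\rceil$ takes $O(r)$ finite values on $D(r)$.

If it takes $2l$ values, we can select $l$ points whose $j$-th coordinates increase in modulus by factors greater than $2$. Their $2^l$ subset sums are distinct points of $\Lambda\cap lB(r)$. So $2^l\le(l2^{r+1}+1)^d$, whence $l\ll r$.

Now let $n-\tau<\alpha\le n$, and choose $\tau'$ with $n-\alpha<\tau'<\tau$. For every large $k$, there is an $r$, tending to infinity with $k$, such that $N(t_k\wedge r)\gg2^{\tau'r}$. Let $F_k$ be the projection of $D(t_k\wedge r)$. The distinct sets $F_k$ have total cost
$$\ll\sum_{r\ge1}r^d2^{(n-\alpha-\tau')r}<\infty.$$
Thus (C) holds, and $\dim W(\eta)\le\alpha$. ∎

## 7. Exponents.

We prove Proposition 2. Let $\mathcal A$ be the affine hull of $\mathcal M$, and let $p$ be the orthogonal projection onto its direction. It suffices to treat a probability measure $\mu$ with a smooth, compactly supported density on $\mathcal M$.

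The manifold $\mathcal M$ is of finite type in $\mathcal A$. By [17, Chapter VIII, §3.2], this implies that $|\hat\mu(y)|\ll|py|^{-\gamma}$ for some $0<\gamma<1$. Using a Fejér kernel of order about $1/\epsilon$, we deduce that
$$\mu\{\theta:\|y\cdot\theta\|\le\epsilon\}\ll\big(\epsilon/\min\{1,|py|\}\big)^\gamma\qquad(py\ne0).\tag{21}$$

For a proper box $t$, put $H(t)=2+\max_j|t_j|$. The series $\sum_tH(t)^{-d-1}$ converges. By the Borel–Cantelli lemma, $\mu$-almost every $\theta$ lies in only finitely many $S_1(t)$ with $\mu(S_1(t))\le H(t)^{-d-1}$. Fix such a $\theta$, and put $\beta=(d+1)/\gamma$. For all but finitely many $t$ with $\theta\in S_1(t)$, Lemma 5(a) and (21) give
$$\min\{1,|py|\}\ll H(t)^\beta|z|_t\quad\text{for all }z=(y,\xi)\in\Lambda.\tag{22}$$

For any fixed $\theta'\in\mathcal A$, it follows that
$$\|y\cdot\theta'\|\le\|y\cdot\theta\|+\|py\cdot(\theta'-\theta)\|\ll H(t)^\beta|z|_t.$$
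By Lemma 5(a), $\theta'\in S_{CH(t)^\beta}(t)$, with $C$ independent of $t$.

Suppose that one of our systems has a solution at $\theta$, with parameters $X$ and $w>0$. Choose $Y_i\ge1$, of product $X^{nw}$, such that $\|L_i(x)+\theta_i\|\le1/Y_i$. In the ordinary case, take them equal. The associated box $t$ satisfies $\theta\in S_1(t)$ and $H(t)\ll\log X$. Hence the same system is solvable at $\theta'$, up to powers of $\log X$. Each of the four exponents at $\theta'$ is therefore at least its value at $\theta$.

Finally, let $\mathcal A=\mathbf R^n$. Then (22) gives $|z|_t\gg(\log X)^{-\beta}$ whenever $y\ne0$. With $Z=C(\log X)^\beta$ and $C$ large, we obtain
$$\Psi(ZX)\ge X^w/Z.$$
This bounds $w^\times(A,\theta)$ and $\hat w^\times(A,\theta)$ from above by the stated upper and lower limits.

Conversely, if $D(u)=\{0\}$, Lemma 5(a) gives $S_\kappa(u)=\mathbf T^n$. For every target and every large $X$, there is thus an $x$ with
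$$|x|\ll X,\qquad\prod_i\|L_i(x)+\theta_i\|\ll\Psi(X)^{-n}.$$
This gives the reverse bounds.

The same argument applies when the $Y_i$ are required to be equal. Then $\Psi(X)$ becomes the least norm of a non-zero $y$ with $\|{}^tAy\|<1/X$, and the two limits are $1/\hat w({}^tA)$ and $1/w({}^tA)$. ∎
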